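# The endomorphism algebra of the Whittaker sheaf on Bun_G

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a split reductive group over a $p$-adic field, we prove that the endomorphisms of any finite sum of Bernstein summands of the Whittaker sheaf form a vector bundle on the stack of $L$-parameters. This reduces full faithfulness of the Fargues–Scholze functor to irreducible parameters of Levi subgroups, and proves it on every principal series component.

## 1. Introduction

### 1.1. Context and motivation

Exceptional pushforward along stacky maps of v-stacks was constructed in [GHW], in order to study the local Langlands correspondence through sheaves on $\mathrm{Bun}_G$. The central problem about these sheaves is the categorical conjecture of Fargues and Scholze [FS, X.1.4].

Let $G$ be a split reductive group over a finite extension $E$ of $\mathbf Q_p$, with Weil group $W$. Put $\Lambda=\overline{\mathbf Q}_\ell$, with $\ell\ne p$. Fix a Borel subgroup $B=TN$, a pinning, and a nontrivial character $\psi$ of $E$. Let $\mathcal W$ be the Gelfand–Graev representation $\text{c-Ind}_{N(E)}^{G(E)}\psi$, extended by zero to $\mathrm{Bun}_G$. The spectral action gives a functor
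$$a_\psi:\mathrm{QCoh}(\mathrm{Par}_G)\to D(\mathrm{Bun}_G),\qquad \mathcal F\mapsto\mathcal F*\mathcal W.$$
The conjecture predicts that $a_\psi$ is fully faithful and underlies an equivalence $\mathrm{IndCoh}(\mathrm{Par}_G)\simeq D(\mathrm{Bun}_G)$. Full faithfulness is one of the two assertions to which Hansen and Mann reduce the conjecture, under their hypotheses [HM, §1.2].

### 1.2. Main results

A parameter is *irreducible* if it factors through no proper parabolic subgroup. Each connected component $\mathcal C$ of $\mathrm{Par}_G$ comes from a standard Levi subgroup $M$ and a component $\mathcal C_M\subset\mathrm{Par}_M$ of irreducible parameters. Write $\mathcal H(-,-)$ for the $\mathrm{QCoh}(\mathrm{Par}_G)$-valued Hom on $D(\mathrm{Bun}_G)$.

**Theorem 1.1.** *Let $G$ be any split reductive group over $E$, and let $\mathcal C$ be any component of $\mathrm{Par}_G$.*

1. *If $\mathcal W'$ is a sum of finitely many Bernstein summands of $\mathcal W$ lying over $\mathcal C$, then $\mathcal A=\mathcal H(\mathcal W',\mathcal W')$ is a vector bundle on $\mathcal C$, placed in degree zero.*
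2. *The functor $a_\psi$ is fully faithful over $\mathcal C$ if and only if the corresponding functor for $M$ is fully faithful over $\mathcal C_M$.*

**Corollary 1.2.** *The functor $a_\psi$ is fully faithful over $\mathcal C$ whenever $M$ is a product of general linear groups. This covers:*

- *for every split $G$, all components containing a parameter which factors through $\widehat T$, including the unipotent component;*
- *for $G_2$, all components of reducible parameters;*
- *for $\mathrm{GL}_n$, the whole stack.*

There is no restriction on $p$, and Theorem 1.1 uses no classical local Langlands correspondence.

The main difficulty is that $\mathcal C$ has irreducible components, such as that of the Steinberg parameter, which are invisible over the generic point of the coarse moduli space. We reach them by means of a connection. The proof has four stages.

1. We prove a Casselman–Shalika formula and a lower bound for the cohomological degrees of $\mathcal A$ (§3).
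2. A Chern class on the Hecke stack acts trivially on $\mathcal W$. When legs collide, its residue is the action of $\widehat{\mathfrak g}$. This gives a connection, which forces the local cohomology of $\mathcal A$ at each closed point to be injective (§4).
3. We show that generic supercuspidal representations have irreducible parameters (§5).
4. Eisenstein series then show that $\mathcal A$ can be recovered from its local cohomology, and they compute its rank (§6).

### 1.3. Comments and conventions

The closest earlier work is [HM]. It proves the whole conjecture for $\mathrm{GL}_n$, assuming that enhanced Whittaker coefficients are compatible with Eisenstein series. This conditional result is extended in [HSX] to other groups whose classical correspondence is known, and [Cas] studies its consequences at generic parameters. We do not assume that compatibility. Zhu [Zhu] proves a tame equivalence on the stack of isocrystals. That stack is compared with $\mathrm{Bun}_G$ in [GHILZ], where compatibility with the spectral action is left as a conjecture.

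We do not prove essential surjectivity, nor full faithfulness at irreducible parameters of a general group.

Theorem 1.1 is modelled on results over a complex curve: the reducible locus is treated in [GLC3], and a vector bundle with connection is produced on the irreducible locus in [GLC4]. Several other ideas are borrowed.

- The filtration in §3.1 goes back to [BG]; see [Ham] for the Fargues–Fontaine curve.
- The Casselman–Shalika formula is due to [FGV, NP], and to [ILZ] for Witt vectors. We follow the reduction of [NP].
- The Chern class is the one used by Ginzburg [Gin]. The expectation that derived Hecke operators act as differential operators appears in [Bera].
- The passage from representations of $W^I$ to quasicoherent sheaves is Drinfeld's; see [LZ].

All functors are derived. We write $j:[*/G(E)]\to\mathrm{Bun}_G$ for the open embedding, and identify a representation $\pi$ with $j_!\pi$. We put $\mathrm{Div}=\mathrm{Div}^1$ and $C=\mathbf C_p^\flat$. "Very general" means outside a countable union of proper closed subsets.

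## 2. The spectral action

We use the following results.

**(Q1) Sheaves** [Sch1, Sch2]. We use the six-functor formalism with $\Lambda$-coefficients adopted in [HHS], obtained by base change from motivic sheaves. It satisfies excision, includes the stacky maps used below, and agrees with $D_{\rm lis}$ on $\mathrm{Bun}_G$. For classifying stacks of $p$-adic groups, $!$-pushforward is group homology.

An object over $\operatorname{Spa}C$ has an underlying complex. This functor is conservative, preserves colimits, and gives the usual $\ell$-adic cohomology of smooth affinoids. Degree bounds refer to this complex.

The space $\mathrm{Div}$ is proper and smooth, with dualizing complex $\Lambda(1)[2]$. Cohomology of local systems on $\mathrm{Div}^I$ is continuous cohomology of $W^I$. The class $c_1(\mathcal O(1))$ generates $H^2(\mathrm{Div},\Lambda(1))$ [Far].

**(Q2) Hecke operators** [FS, VI, IX, X; Sch2]. For $V\in\operatorname{Rep}\widehat G^I$, the Satake sheaf $\mathcal S_V$ is universally locally acyclic over $\mathrm{Div}^I$. The functor $V\mapsto\mathcal S_V$ is fully faithful and compatible with convolution, fusion and constant terms. Satake sheaves have no negative Ext groups.

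The operators $T_V$ preserve compact objects, have biadjoints $T_{V^*}$, and come from the spectral action. Write $\mathrm{Par}_G=[Z/\widehat G]$. For compact $A$ we have
$$\operatorname{RHom}(A,T_VX)=(V\otimes\mathcal H(A,X))^{\widehat G},$$
where $W^I$ acts through the universal parameter. The parameters of representations are compatible with twisting and with normalized parabolic induction $i_P$.

**(Q3) Parameters** [FS, VIII, X.2; DHKM]. The connected components of $Z$ are reduced affine local complete intersections. The ring $R=\Gamma(\mathcal C,\mathcal O)$ is a finitely generated domain. The closed orbits in $\mathcal C$ are those of the semisimple parameters, namely the twists $\phi_M\chi$ of one irreducible parameter of $M$ by unramified homomorphisms $\chi:W\to Z(\widehat M)^\circ$. The component $\mathcal C_M$ is a gerbe over its smooth coarse space.

**(Q4) Whittaker models** [BH, CS]. The Bernstein summands $\mathcal W_{\mathfrak s}$ are finitely generated and projective. For irreducible $\pi$, the space $\operatorname{Hom}(\mathcal W,\pi)$ has dimension at most one; we call $\pi$ *generic* if it is nonzero. If $P$ is opposite to a standard parabolic, then
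$$\operatorname{RHom}(\mathcal W,i_PY)=\operatorname{RHom}(\mathcal W_M,Y).$$

The Bernstein centre of each block over $\mathcal C$ is finite over $R$, by (Q2) and (Q3). Since $j^*T_V\mathcal W'$ is compact, each isotypic component of $\mathcal A$ therefore has bounded cohomology, finitely generated over $R$.

**(Q5) Cuspidal sheaves** [HHS, §§1.2–1.3]. The category $D(\mathrm{Bun}_G)$ is the orthogonal sum of two subcategories. One is generated by the Eisenstein series $\mathrm{Eis}_P=\mathrm{Eis}_{P!}$ from proper parabolics. The other consists of the *cuspidal* sheaves, those killed by all $\mathrm{CT}_{P!}$ for proper $P$. A cuspidal sheaf is both $!$-extended and $*$-extended from the semistable locus, and its stalks have vanishing proper Jacquet modules.

## 3. Eisenstein and Poincaré series

### 3.1. Hecke operators on Eisenstein series

Let $P=MU$. The *degree* of an $M$-bundle is the degree of the associated line bundle $\det\operatorname{Lie}U$. A $P$-reduction of the trivial bundle is a map from the curve to $G/P$, where this line bundle is anti-ample. So it has degree at most zero, with equality only if it is constant. Hence
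$$j^*\mathrm{Eis}_PY=\begin{cases}0&\text{if }Y\text{ lives in positive degree},\\ i_Pj^*Y&\text{if }Y\text{ lives in degree zero}.\end{cases}\tag{3.1}$$
For a representation $\sigma$ of $M(E)$ we have $\mathrm{Eis}_P\sigma=i_P\sigma$.

Decompose $V|_{\widehat M^I}=\bigoplus V^k$, where $T_{V^k}$ raises degrees by $k$.

**Lemma 3.1.** *The object $T_V\mathrm{Eis}_PY$ has a finite increasing $W^I$-equivariant filtration $F_{\le k}$, with graded pieces $\mathrm{Eis}_P(T_{V^k}Y)$. It is natural in $V$ and $Y$, and compatible with fusion.*

*Proof.* The object is a $!$-pushforward from the stack of $P$-bundles with a modification of the induced $G$-bundle. Stratify this stack using $\mathrm{Gr}_P\to\mathrm{Gr}_G$ [FS, VI.3]. The locus where the degree increases by at most $k$ is open, and each stratum is a union of components of the Hecke stack $\mathrm{Hck}_P$.

The map $\mathrm{Hck}_P\to\mathrm{Hck}_M\times_{\mathrm{Bun}_M}\mathrm{Bun}_P$ which remembers the modified $P$-bundle is a twisted form of $\mathrm{Gr}_P\to\mathrm{Gr}_M$. It therefore pushes $\mathcal S_V$ forward to $\mathcal S_{V^k}$, with the shift and twist absorbed by the normalization of $\mathrm{Eis}_P$. Base change identifies the graded pieces. The compatibilities follow from those of the stratification. ∎

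In particular, Hecke operators preserve Eisenstein sheaves and, by adjunction, cuspidal sheaves.

### 3.2. The Casselman–Shalika formula

The character $\psi$ defines a sheaf $\mathcal L$ on $\mathrm{Bun}_{\mathbf G_a}=[*/E]$. Gluing at a point of the curve gives a map $B_{\rm dR}/B_{\rm dR}^+\to[*/E]$. Over the line $\mathbf A^1$ of simple poles, the corresponding $E$-torsor is the perfectoid open disc $\mathbb D=\mathcal{BC}(\mathcal O(1))$. Thus $R\Gamma_c(\mathbf A^1,\mathcal L)=0$.

Let $\mathcal T$ be a $T$-bundle with maps $s_\alpha:\alpha(\mathcal T)\to\mathcal O$ for the simple roots $\alpha$. Let $\mathrm{Bun}_N^{\mathcal T}$ be the fibre of $\mathrm{Bun}_B$ over $\mathcal T$, and put $n=-\deg(\operatorname{Lie}N)_{\mathcal T}$. The sum of the pushouts along the $s_\alpha$ maps this fibre to $\mathrm{Bun}_{\mathbf G_a}$. Let $\mathcal W_{\mathcal T,s}$ be the $!$-pushforward of $\mathcal L[n]$ from $\mathrm{Bun}_N^{\mathcal T}$ to $\mathrm{Bun}_G$.

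For $D=\sum\lambda_ix_i$ with the $\lambda_i$ dominant, take $\mathcal T=\mathcal O(-D)$ with its canonical maps, and call the result $\mathcal W_D$. Then $\mathcal W_0=\mathcal W$.

The semi-infinite orbits filter $T_{\boxtimes V_{\lambda_i}}\mathcal W$ as in Lemma 3.1. We choose the sign of modifications so that the open stratum is $\mathrm{Bun}_N^{\mathcal O(-D)}$. This gives a map
$$\mathcal W_D\longrightarrow T_{\boxtimes V_{\lambda_i}}\mathcal W.\tag{3.2}$$
Here we suppress a Tate twist on the $i$th leg, which depends only on $\lambda_i$.

**Proposition 3.2.** *The map (3.2) is an isomorphism where the legs are distinct. For two equal legs, it is the inclusion of the summand $T_{V_{\lambda_1+\lambda_2}}\mathcal W$.*

We first make a local calculation. Let $t$ be a uniformizer of $B_{\rm dR}^+$. For a coweight $\mu$, pull $\mathcal L$ back to $LN$ along $u\mapsto\sum t^{\langle\alpha,\mu\rangle}u_\alpha$. If $\mu+\nu$ is dominant, the result descends to a sheaf $\mathcal L_\mu$ on $S_\nu=LN\cdot t^\nu$. Put
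$$\Phi^\mu_\nu(V)=R\Gamma_c(S_\nu,\mathcal S_V\otimes\mathcal L_\mu)[\langle2\rho,\nu\rangle].$$

**Lemma 3.3.** *If $\mu$ is not dominant, then $\Phi^\mu_\nu(V)=0$. Suppose $\mu$ is dominant and $V$ is a tensor product of minuscule and quasi-minuscule representations. Then $\Phi^\mu_\nu(V)$ lies in degree zero and has dimension $[V_\mu\otimes V:V_{\mu+\nu}]$.*

*Proof.* The first claim holds because $\mathcal S_V$ is $L^+N$-equivariant, while the character is nontrivial on $L^+N$.

Convolution filters $\Phi^\mu_\nu(V\otimes V')$ with pieces $\Phi^\mu_{\nu_1}(V)\otimes\Phi^{\mu+\nu_1}_{\nu-\nu_1}(V')$, for $\mu+\nu_1$ dominant. So we may take $V=V_\gamma$ minuscule or quasi-minuscule. The required multiplicity is the dimension of the $\nu$-weight space of $V/\sum_\alpha f_\alpha^{\langle\alpha,\mu\rangle+1}V$, where the $f_\alpha$ are the lowering operators.

If $\nu$ is extremal, this dimension is one. Also $S_\nu\cap\mathrm{Gr}_{\le\gamma}=L^+N\cdot t^\nu$, on which $\mathcal L_\mu$ is trivial. The claim follows.

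There remains the case where $\gamma$ is quasi-minuscule and $\nu=0$. Let $h_\alpha$ be the polar part of $u_\alpha$ on $S_0\cap\mathrm{Gr}_{\le\gamma}$, and let $P_\alpha=M_\alpha U_\alpha$ be the parabolic attached to $\alpha$.

A point where $h_\alpha$ has a pole of order $k\geq1$ projects to the orbit of $k\alpha^\vee$ in $\mathrm{Gr}_{M_\alpha}$. Hence $k=1$ and $\alpha^\vee$ is an extremal weight of $V$. The fibre of this projection is then a single $L^+U_\alpha$-orbit, so every other $h_\beta$ vanishes on it. Compatibility with constant terms shows that $h_{\alpha!}\mathcal S_V$ restricts to $\Lambda[2]$ on $\mathbf G_m$. It also shows that the image of $H^2_c(\mathbf G_m)$ in $V(0)$ is $f_\alpha V(\alpha^\vee)$. These lines are linearly independent in the quasi-minuscule representation.

Let $I$ be the set of such $\alpha$ with $\langle\alpha,\mu\rangle=0$, and put $K=(\sum_Ih_\alpha)_!\mathcal S_V$ on $\mathbf A^1$. Then $K|_{\mathbf G_m}=\Lambda^I[2]$. Let $K'$ be the extension by zero of this restriction, and let $i$ be the inclusion of the origin. Since the cone of $K'\to K$ is supported at the origin, $\Phi^\mu_0(V)$ is the pushout of
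$$R\Gamma_c(K'\otimes\mathcal L)\longleftarrow i^!K'\longrightarrow i^!K.$$
For these sheaves $i^!=R\Gamma_c$, so $i^!K=V(0)$. The left term is $\Lambda^I[1]$, and the left arrow has fibre $H^0(i^!K')=\Lambda^I$. Therefore
$$\Phi^\mu_0(V)=V(0)\Big/\bigoplus_{\alpha\in I}f_\alpha V(\alpha^\vee).\qquad∎$$

*Proof of Proposition 3.2.* For one leg, push the stratum indexed by $\mu$ forward to $\mathrm{Bun}_N^{\mathcal O(-\mu x)}$. Up to shift, the stalks are $\Phi^\mu_{-\mu}(V_\lambda^*)$. For $\mu=\lambda$ the fibre is a point, so this complex is one-dimensional.

Embed $V_\lambda^*$ in a tensor product $V$ as in Lemma 3.3. For dominant $\mu$, the total dimension of $\Phi^\mu_{-\mu}(V)$ is $[V:V_\mu^*]$, and the copies of $V_\mu^*$ account for all of it. So the strata with $\mu\ne\lambda$ contribute nothing.

Distinct legs are handled by factorization. For equal legs, use the one-leg statement, noting that the other summands of $V_{\lambda_1}\otimes V_{\lambda_2}$ vanish on the open stratum. ∎

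### 3.3. A vanishing theorem

Coinvariants under the additive group $E$ are exact. So a lower bound for compactly supported cohomology descends along $E$-torsors. For $k\geq1$, the space $\mathcal{BC}(\mathcal O(k))$ admits the $E^{k-1}$-torsor $\mathbb D^k$, by the exact sequence
$$0\to\mathcal O^{k-1}\to\mathcal O(1)^k\to\mathcal O(k)\to0.$$

**Lemma 3.4.** *Let $\mathcal E$ be a vector bundle on the relative curve over $\mathbb D^n$. Suppose it is an iterated extension of line bundles $\mathcal O(e_1),\dots,\mathcal O(e_r)$ with $\sum e_i=0$. Then the space of trivializations of $\mathcal E$ has $H^i_c=0$ for $i<n$.*

*Proof.* The determinant maps $\mathcal{BC}(\mathcal E)^r$ to $E$, and $E^\times$ is a disjoint union of compact open subsets of $E$. Replacing $\mathcal E$ by $\mathcal E^r$, we may therefore prove the bound for $\mathcal{BC}(\mathcal E)$ instead. By exhaustion, we may replace the base by an open polydisc $Y$ contained in an affinoid one.

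Choose a positive $k>\max e_i$, and maps $\mathcal O(e_i)\to\mathcal O(k)$ with disjoint reduced divisors. Over an affinoid base, positive line bundles have no $H^1$ [FS, II.2.5]. So these maps extend to a triangular map $\mathcal E\to\mathcal O(k)^r$, whose cokernel is a sum of $rk$ skyscrapers. After passing to $E$-torsors, $\mathcal{BC}(\mathcal E)$ becomes the zero locus in $Y\times\mathbb D^{rk}$ of $rk$ functions, each on some untilt.

Put $d=n+rk$. Every intersection of the nonvanishing loci of these functions is exhausted by rational subsets of closed polydiscs. By tilting, these are perfections of smooth affinoids of dimension $d$, which have no cohomology above degree $d$ [Berk, §6]. By Poincaré duality, each intersection has $H^i_c=0$ for $i<d$.

By Mayer–Vietoris, the complement of the zero locus has $H_c^i=0$ for $i<d-rk+1$. Excision gives the claim. ∎

**Proposition 3.5.** *Let $\mathcal T$ be a $T$-bundle over $C$ with $\deg\alpha(\mathcal T)\le0$ for all positive $\alpha$. Let $s$ be a family of maps as in §3.2, parametrized by $Y_0$. Assume $Y_0$ is a point or $\mathcal{BC}(\mathcal O(2))$, and let $m$ be its dimension. Let $\widetilde Y\to Y_0\times\mathrm{Bun}_N^{\mathcal T}$ parametrize trivializations of the induced $G$-bundle. Then*
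$$R\Gamma_c(\widetilde Y,\mathcal L)\in D^{\ge m+n}.$$

*Proof.* For each positive root $\beta$, choose $-\deg\beta(\mathcal T)$ points of the curve, with all points distinct. Gluing by simple poles in the corresponding root groups gives a map from a product of $n$ affine lines to $\mathrm{Bun}_N^{\mathcal T}$. For a single root group this is an $E$-torsor. By induction along a central series of $N$, it is a composite of $E$-torsors. Thus $\mathbb D^{m+n}$ covers $Y_0\times\mathrm{Bun}_N^{\mathcal T}$ by a composite of $E$-torsors.

Embed $G\times\mathbf G_a$ in some $\mathrm{GL}_r$. Unless $\widetilde Y$ is empty, Lemma 3.4 applies to the resulting vector bundle. The compactly supported cohomology of its space of trivializations contains, as a summand, the compact induction of the corresponding cohomology for $G\times\mathbf G_a$. So the latter satisfies the same bound. Now take $\psi$-coinvariants and descend along the $E$-torsors. ∎

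**Corollary 3.6.** *For every $V$, we have $j^*T_V\mathcal W\in D^{\ge0}$. In particular $\mathcal A\in D^{\ge0}$. Also $j^*T_V\pi\in D^{\ge0}$ for generic supercuspidal $\pi$.*

*Proof.* The first claim combines Propositions 3.2 and 3.5, and the second follows from (Q4).

For the third, the universal unramified twist of $\pi$ is finitely generated projective. It is therefore a summand of a power of the progenerator $\mathcal W_{\mathfrak s}$ of its block. After forgetting the Weil action, $T_V$ commutes with this twist by the projection formula. ∎

## 4. The connection

### 4.1. A Chern class

Fix a faithful representation $\varrho$ of $G$. Its trace form $(\ ,\ )$ on coweights is positive definite.

Consider a modification $\mathcal E\dashrightarrow\mathcal E'$ at $x$, and a second point $y\in\mathrm{Div}$. We take both bundles on the completion along $x+y$. The classes $\mathrm{ch}_2(\varrho\mathcal E_y)$ and $\mathrm{ch}_2(\varrho\mathcal E'_y)$ are canonically identified away from the diagonal $\Delta=\{x=y\}$. Their difference is thus a class in $H^4$ with supports on $\Delta$. Purity turns it into a class
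$$c\in H^2(\mathrm{Hck},\Lambda(1))$$
on the local Hecke stack. Cup product gives natural maps $c_V:\mathcal S_V\to\mathcal S_V(1)[2]$.

By construction, $c$ is additive under composition of modifications. In particular, $c_V$ corresponds to $-c_{V^*}$ under adjunction.

Suppose the modification is one of $P$-bundles, and that on $M$-bundles it is the twist by $\nu(\mathcal O(x))$ for a central cocharacter $\nu$. Write $\varrho=\bigoplus\varrho_k$ for the $\nu$-weight spaces, and put $\chi_\nu=\prod(\det\varrho_k)^k$. Then
$$c=c_1\big(\chi_\nu(\mathcal E_M)_x\big).\tag{4.1}$$
Indeed, the Chern character depends only on the $M$-bundle. Expanding $\mathrm{ch}_2(\varrho_k\otimes\mathcal O(k\Delta))$ gives (4.1), up to a multiple of the self-intersection of $\Delta$. That class is zero, since its degree is the Euler characteristic of $R\Gamma(W,\Lambda)$.

**Definition 4.1.** An object $X$ is *$c$-trivial* if, for every $V$, the map $c_V:T_VX\to T_VX(1)[2]$ is zero on $\mathrm{Bun}_G\times\mathrm{Div}$.

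**Lemma 4.2.** *The sheaf $\mathcal W$ and its summands are $c$-trivial. If $X$ is $c$-trivial, so is its local cohomology $\Gamma_OX$ along a closed orbit $O\subset Z$.*

*Proof.* By (4.1), $c$ vanishes on the open stratum in (3.2). So Proposition 3.2 gives the first claim.

For the second, use naturality of $c_V$. Maps from an object supported on $O$ to $T_V\Gamma_OX$ are the same as maps to $T_VX$. ∎

### 4.2. Residues

Let $\theta:\mathcal S_V\to\mathcal S_{V'}(1)[2]$ be a map at a leg labelled $0$, and let $U\in\operatorname{Rep}\widehat G^I$. Convolving with $\mathcal S_U$ on either side gives two maps
$$\theta^l,\theta^r:\mathcal S_{V\boxtimes U}\to\mathcal S_{V'\boxtimes U}(1)[2].$$
Factorization identifies them away from the diagonals $\Delta_i=\{x_0=x_i\}$. So their difference is canonically a map with supports in $\bigcup\Delta_i$.

By (Q2) and purity, the Hom complex with supports in an intersection of $k$ diagonals lies in degrees at least $2k$. By Mayer–Vietoris, the space of degree two maps with supports in $\bigcup\Delta_i$ is therefore *discrete*. The Gysin maps identify it with
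$$\bigoplus_{i\in I}\operatorname{Hom}_{\widehat G^I}(V\otimes_iU,V'\otimes_iU),$$
where $\otimes_i$ places $V$ on the $i$th factor. Call the components of $\theta^l-\theta^r$ its *residues*.

Discreteness has a useful consequence. The homotopy between $\theta^l-\theta^r$ and the sum of the Gysin images of its residues is canonical. It is thus natural in $U$ and compatible with fusion.

**Proposition 4.3.** *There is a map $\xi:\mathcal S_{\widehat{\mathfrak g}}\to\mathcal S_{\mathbf 1}(1)[2]$ with the following properties.*

1. *Its $i$th residue is the action of $\widehat{\mathfrak g}$ on $U$ through the $i$th factor.*
2. *If $X$ is $c$-trivial, then $\xi$ vanishes on $X$, and the natural transformation $\operatorname{RHom}(X,\xi(-))$ is null.*

*Proof.* By factorization, the residues for $U_1\boxtimes U_2$ are those for $U_1$ and $U_2$. Fusion then shows that the one-leg residue is a derivation with respect to tensor products in $U$. By Tannaka duality it is given by an element
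$$\Omega(\theta)\in(\operatorname{Hom}(V,V')\otimes\widehat{\mathfrak g})^{\widehat G}.$$
This construction commutes with composition by maps of representations, and with convolution by an identity map.

Take $\theta=c_{V_\lambda}$ and $U=V_\mu$. The scalar by which the residue acts on $V_{\lambda+\mu}$ can be computed on the open Schubert stratum, and there on modifications of $T$-bundles. By (4.1), changing the order of the two modifications changes $c$ by $\pm(\lambda,\mu)$ times the class of $\mathcal O(\Delta)$ with its canonical section. Thus the highest weight diagonal entry of $\Omega(c_{V_\lambda})$ is $\pm(\lambda,-)\in\widehat{\mathfrak t}$.

Now put $\xi_V=\mathrm{ev}\circ(c_V*\mathrm{id}_{V^*})$. The maps $\Omega(\xi_V):V\otimes V^*\to\widehat{\mathfrak g}$ are equivariant, and their images together contain $\widehat{\mathfrak t}$. So finitely many of them are jointly surjective. Compose their sum with an equivariant section to obtain $\xi$ satisfying (1).

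Property (2) follows because $c_V$ and $-c_{V^*}$ correspond under adjunction. ∎

### 4.3. Injectivity

**Lemma 4.4.** *Let $A$ be a reduced complete noetherian local ring with a coefficient field $K$ of characteristic zero. Let $Q$ be a module supported at the closed point. Suppose there is an additive map $\nabla:\operatorname{Hom}_A(\widehat\Omega_{A/K},Q)\to Q$ such that*
$$\nabla(fv)=f\nabla(v)+v(df).\tag{4.2}$$
*Then $Q$ is injective.*

*Proof.* The map $\nabla$ is $K$-linear. Up to sign, its dual is a continuous connection on the pseudocompact module $F=\operatorname{Hom}_K(Q,K)$.

Choose a minimal surjection $A^J\to F$ from a product of copies of $A$. The connection lifts to a connection $d+\Theta$ on $A^J$, with $\Theta$ continuous and linear. Let $\mathfrak a$ be the ideal generated by the coordinates of the elements of the kernel. It is proper by minimality. Since $d+\Theta$ preserves the kernel, we have $d\mathfrak a\subset\mathfrak a\widehat\Omega_{A/K}$.

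Under any local $K$-algebra map $A\to K'[[t]]$ with $K'/K$ finite, the ideal generated by $\mathfrak a$ is proper and stable under $d/dt$. It is therefore zero. Since $A$ is reduced, $\mathfrak a=0$. Hence $F=A^J$, and $Q$ is injective. ∎

**Warning 4.5.** It is essential that (4.2) involves derivations with values in $Q$. Vector fields on $Z$ preserve its irreducible components, so they cannot compare ranks on different components.

**Proposition 4.6.** *For each closed orbit $O$, the complex $\Gamma_O\mathcal A$ is a direct sum of shifts of injective equivariant sheaves.*

*Proof.* Put $\mathcal K=\Gamma_O\mathcal A=\mathcal H(\mathcal W',\Gamma_O\mathcal W')$. It is bounded below by Corollary 3.6. Write $H_I(U)=(U\otimes\mathcal K)^{\widehat G}$, a complex with $W^I$-action.

*Step 1.* For $i\in I$, restriction to $\Delta_i$ followed by the action of $\widehat{\mathfrak g}$ gives a $W^I$-equivariant map
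$$\alpha_i:R\Gamma\big(W,H_{\{0\}\sqcup I}(\widehat{\mathfrak g}\boxtimes U)\big)\to H_I(U),$$
where cohomology is taken along leg $0$. By Proposition 4.3(1), the sum $\alpha=\sum\alpha_i$ is obtained from $\xi^l-\xi^r$ by applying the trace $R\Gamma(W,\Lambda(1))[2]\to\Lambda$.

One of these two maps is $T_U$ applied to $\xi$ on $\Gamma_O\mathcal W'$. The other is induced by $\operatorname{RHom}(\mathcal W',\xi(-))$. By Lemma 4.2 and Proposition 4.3(2), we may choose a nullhomotopy of each, independently of $U$. This gives a nullhomotopy of $\alpha$ which is natural in $U$ and compatible with fusion.

The definition of $\alpha$ is functorial in $\mathcal K$. So every direct summand of $\mathcal K$ has such a nullhomotopy too.

*Step 2.* Let $Q$ be the lowest cohomology sheaf of $\mathcal K$, shifted to degree zero. By the moduli description of $Z$,
$$Q':=\operatorname{Der}(\mathcal O_Z,Q)=Z^1(W,\widehat{\mathfrak g}\otimes Q).$$
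Make $Q''=Q\oplus Q'$ into an equivariant module by the rule $f(q,v)=(fq+v(df),fv)$. This gives extensions of $W^I$-representations
$$0\to(U\otimes Q)^{\widehat G}\to(U\otimes Q'')^{\widehat G}\to(U\otimes Q')^{\widehat G}\to0.\tag{4.3}$$

Differentiating the universal parameter shows that the cocycle of (4.3) is $(w_i)\mapsto\sum_iv(w_i)$, with the $i$th term acting through the $i$th factor. So (4.3) is the image under $\alpha$ of the tautological cocycle, naturally in $U$ and $I$.

Since $Q$ is the lowest cohomology sheaf, a nullhomotopy of this class with coefficients in $\mathcal K$ is the same as a splitting of (4.3). Step 1 therefore gives splittings which are natural in $U$ and compatible with fusion.

For $|I|=1$, they define a $\widehat G$-equivariant linear section $Q'\to Q''$. For $|I|=2$, they show that this section commutes with all matrix coefficients of the universal parameter. These generate $\mathcal O_Z$. So the section is $\mathcal O_Z$-linear, and its first component $\nabla$ satisfies (4.2).

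*Step 3.* Let $\eta$ be the generic point of $O$. The first order differential operator $\nabla$ localizes at $\eta$, and (4.2) extends by continuity to $\widehat{\mathcal O}_{Z,\eta}$. This ring is reduced, by (Q3) and excellence. Restrict $\nabla$ to derivations over a coefficient field. Lemma 4.4 shows that $Q_\eta$ is injective.

For an equivariant coherent sheaf $\mathcal G$ and $k>0$, the sheaf $\mathcal Ext^k(\mathcal G,Q)$ is equivariant, supported on $O$, and zero at $\eta$. So it vanishes, and $Q$ is injective. It splits off from $\mathcal K$, and we repeat Steps 2 and 3 with the complement. ∎

## 5. Generic supercuspidal representations

### 5.1. Vanishing of constant terms

**Proposition 5.1.** *If $\mathfrak s$ is a generic supercuspidal block, then $X=\mathcal W_{\mathfrak s}$ is a cuspidal sheaf. Hence so is every representation in $\mathfrak s$.*

*Proof.* Suppose not. By (Q5), the functor $\Psi(Y)=\operatorname{RHom}(X,\mathrm{Eis}_PY)$ is nonzero for some maximal parabolic $P=MU$. By (3.1), there is a largest degree in which it is nonzero. We consider only objects $Y$ in that degree.

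Choose a nontrivial irreducible representation $V$ of the adjoint quotient of $\widehat G$ whose lowest graded piece is a character $\nu$ of $\widehat M$. The operator $T_\nu$ twists by a central modification and is invertible. Write $Y=T_\nu Y'$, forgetting the Weil action. Lemma 3.1 gives
$$\Psi(T_\nu Y')\simeq\operatorname{RHom}(X,T_V\mathrm{Eis}_PY').\tag{5.1}$$
We draw two consequences.

First, let $z$ be the automorphism of $Y$ given by the central element $\nu(\varpi)$, where $\varpi$ is a uniformizer. Up to inversion and a scalar, it is the action on $T_\nu Y'$ of an element of $W$. The characteristic polynomial of that element on $V$ is constant on the block $\mathfrak s$. So there is a nonzero polynomial $f$ such that $f(z)$ kills every $\Psi(Y)$.

Second, $c_V$ acts by zero on (5.1), by Lemma 4.2. Pull back to the Lubin–Tate $E^\times$-torsor over $\mathrm{Div}$, where $T_\nu Y'$ becomes constant. By (4.1), the class $c$ becomes $\pm\beta\cup\kappa$. Here $\kappa\ne0$ is the Kummer class of $\varpi$, and $\beta\in H^1(\mathrm{Bun}_M,\Lambda)$ is the pullback of the valuation under
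$$\chi_\nu:\mathrm{Bun}_M\to\mathbf Z\times[*/E^\times].$$
So $\beta:\Psi(Y)\to\Psi(Y)[1]$ is zero for every $Y$.

Choose $Y$ with $\Psi(Y)\ne0$. Replacing it by the cone of $z-a$ for a suitable $a\neq0$, we may assume that $z-a$ is nilpotent on $Y$. Through the valuation of $\chi_\nu$, any $\Lambda[y^{\pm1}]$-module $L$ gives a local system on $\mathrm{Bun}_M$. We have
$$\Psi(Y\otimes L)=H\otimes_{\Lambda[y^{\pm1}]}L,\qquad H=\Psi(Y\otimes\Lambda[y^{\pm1}])\ne0.$$

The element $\nu(\varpi)$ acts on $\Lambda[y^{\pm1}]$ by $y^{\pm(\nu,\nu)}$. By the first consequence, a nonzero polynomial in $y$ kills $H$. So a shift of $H$ has a direct summand $L=\Lambda[y^{\pm1}]/(g)$, with $g=(y-b)^k$ and $k\geq1$.

For this $L$, the class $\beta$ induces multiplication by $\pm yg'$ from $\operatorname{Tor}_1(L,L)=L$ to $\operatorname{Tor}_0(L,L)=L$. This map is nonzero, contradicting the second consequence. ∎

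### 5.2. Irreducibility

**Theorem 5.2.** *A generic supercuspidal representation $\pi$ has an irreducible parameter.*

*Proof.* Suppose its parameter $\phi$ is reducible. Write $\langle Y,Y'\rangle=R\Gamma_c(\mathrm{Bun}_G,Y\otimes Y')$. Define a quasicoherent complex $\mathcal N$ by
$$R\Gamma(\mathcal F\otimes\mathcal N)=\langle\mathcal F*\mathcal W,\pi^\vee\rangle.$$
The transpose $T_V^t$ of a Hecke operator for this pairing is again a Hecke operator. The representation $\pi^\vee$ is generic for $\psi^{-1}$. By Corollary 3.6 and Proposition 5.1, the sheaf $A=T_V^t\pi^\vee$ is cuspidal and satisfies $j^*A\in D^{\ge0}$.

Whittaker coinvariants are exact, so $\mathcal N\in D^{\ge0}$. The sheaf $Q=H^0(\mathcal N)$ is nonzero, and it is supported on parameters with semisimplification $\phi$.

*Step 1: an eigenvector.* Choose an associated prime $\mathfrak p$ of $Q$. Over an algebraic closure of its residue field, the universal parameter lies in a proper parabolic. So it preserves a highest weight line in some $V_\omega$, with $\omega\ne0$ dominant and in the coroot lattice. It acts on this line by a character $\chi$. This character is smooth and $\Lambda$-valued, since it occurs in $V_\omega\circ\phi$.

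The square of a vector on this line is an eigenvector for $W^2$ with character $\chi\boxtimes\chi$, and it lies in $V_{2\omega}\subset V_\omega\otimes V_\omega$. These are linear conditions. Descending and clearing denominators, we get such a nonzero eigenvector in $V_{2\omega}\otimes\mathcal O_Z/\mathfrak p\subset V_{2\omega}\otimes Q$.

Take a suitable $\widehat G$-isotypic component. For some $V$ and $A=T_V^t\pi^\vee$, we obtain a nonzero eigenvector in
$$H^0\langle T_{V_\omega\boxtimes V_\omega}\mathcal W,A\rangle$$
which lies in the summand given by $V_{2\omega}$.

*Step 2: a section.* On the space $\mathrm{Div}^{(2)}$ of divisors of degree two, put $F_D=\langle\mathcal W_{\omega D},A\rangle$. By Proposition 3.2, the pullback of $F$ to $\mathrm{Div}^2$ is the fibre of
$$\langle T_{V_\omega\boxtimes V_\omega}\mathcal W,A\rangle\to\Delta_*\langle T_{V_\omega^{\otimes2}/V_{2\omega}}\mathcal W,A\rangle.$$

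Let $\mathbb B=\mathcal{BC}(\mathcal O(2))$. The map $\mathbb B\smallsetminus0\to\mathrm{Div}^{(2)}$ is an $E^\times$-torsor. By local class field theory, $\chi^{-1}\boxtimes\chi^{-1}$, adjusted by the twists in (3.2), descends to a local system $\chi'$ associated with this torsor.

Step 1 gives a nonzero class in $H^0(\mathrm{Div}^2,F\otimes\chi')$. Such classes are determined by their restriction to the diagonal, so they are invariant under exchange of the legs. Hence
$$H^0(\mathrm{Div}^{(2)},F\otimes\chi')\ne0.\tag{5.2}$$

*Step 3: the origin.* For $s\in\mathbb B$, take $\mathcal T=\omega(\mathcal O(-2))$ and $s_\alpha=s^{\langle\alpha,\omega\rangle}$. Then $\langle\mathcal W_{\mathcal T,s},A\rangle$ extends $F$ to $\mathbb B$.

At $s=0$, the character is trivial on the unipotent radical of the proper parabolic $P$ defined by $\omega$. So $F_0$ is computed from $\mathrm{CT}_{P!}A$, which is zero.

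All bundles in this family are $G_{\rm der}$-bundles with trivial Kottwitz invariant. The restriction of $j^*A$ to $G_{\rm der}(E)$ is a sum of projective representations in nonnegative degrees. Proposition 3.5, applied to $G_{\rm der}$, therefore gives
$$R\Gamma_c(\mathbb B\smallsetminus0,F)=R\Gamma_c(\mathbb B,F)\in D^{\ge2}.$$
The group $E^\times$ has homological dimension one, and $\mathrm{Div}^{(2)}$ is proper. So $R\Gamma(\mathrm{Div}^{(2)},F\otimes\chi')\in D^{\ge1}$. This contradicts (5.2). ∎

Apply this theorem to Levi subgroups and use (Q4). It follows that every generic block over $\mathcal C$ has a cuspidal support $(M,\sigma)$, where $\sigma$ is generic and has parameter in $\mathcal C_M$.

## 6. Proof of the main theorem

### 6.1. Completeness

Fix a maximal ideal $\mathfrak m\subset R$, with completion $\widehat R$. Let $\phi$ be the corresponding semisimple parameter and $O$ its orbit. Call $\mathcal F\in\mathrm{QCoh}(\mathcal C)$ *complete* if
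$$\mathcal F\simeq\underline{\operatorname{RHom}}(\Gamma_O\mathcal O,\mathcal F).$$
A complete object is recovered functorially from $\Gamma_O\mathcal F$.

Complete objects are closed under limits, and they include the sheaves killed by a power of the ideal of $O$. Completion has finite amplitude, so a complex with complete cohomology sheaves is complete. Limits in $\mathrm{QCoh}(\mathcal C)$ are computed on isotypic components.

**Proposition 6.1.** *Both $\mathcal O\otimes_R\widehat R$ and $\mathcal A\otimes_R\widehat R$ are complete.*

*Proof.* Their isotypic components are derived $\mathfrak m$-complete. So it suffices to treat $K$ and $\mathcal A\otimes K$, where $K$ is the Koszul complex on generators of $\mathfrak m$.

Choose a faithful representation $U$ of $\widehat G$, and let $\mathfrak a\subset\Lambda[W]$ be the annihilator of $U\circ\phi$. Let $J\subset\mathcal O$ be generated by the matrix entries of the elements of $\mathfrak a$, acting through the universal parameter. Parameters in the zero locus of $J$ are semisimple. So $J+\mathfrak m\mathcal O$ cuts out $O$ as a set.

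A sheaf $Q$ killed by $\mathfrak m$ is therefore complete if
$$(V\otimes J^kQ)^{\widehat G}=0\quad\text{for each }V\text{ and all }k\gg_V0.\tag{6.1}$$
Indeed, in that case $Q=R\lim Q/J^kQ$.

If $Q$ is coherent, its isotypic components are finite-dimensional. By Krull's theorem, the support of $\bigcap J^kQ$ misses $O$, which is the only closed orbit in the fibre. So this intersection is zero, and (6.1) holds. This treats $K$.

Each $\mathcal W_{\mathfrak s}$ is a summand of a power of Bernstein's progenerator, the induction of the universal unramified twist of $\sigma$. So $K*\mathcal W'$ lies in the thick subcategory generated by objects $\mathrm{Eis}_P\sigma$, where $\sigma$ has an irreducible parameter inducing $\phi$. It remains to prove (6.1) for $Q=H^i\mathcal H(\mathcal W',\mathrm{Eis}_P\sigma)$.

An element of $(V\otimes J^kQ)^{\widehat G}$ is a sum of elements obtained as follows. Start with a class in
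$$\operatorname{Ext}^i\big(\mathcal W',T_{V\boxtimes(U\boxtimes U^*)^{\boxtimes k}}\mathrm{Eis}_P\sigma\big).$$
Apply elements $a_1,\dots,a_k\in\mathfrak a$ on the $k$ legs carrying $U$. Then contract each $U$ with its dual.

By (3.1), the initial class comes from the step $F_{\le0}$ of the filtration in Lemma 3.1. Each $a_r$ acts by zero on the cohomology of the graded pieces. Indeed, $\mathcal C_M$ is a gerbe, so on it the endomorphism $a_r$ of $U$ lies in $\mathfrak m_\sigma\operatorname{End}(U)$. Here $\mathfrak m_\sigma$ is the maximal ideal of the parameter of $\sigma$, which kills $\sigma$ and its Hecke translates.

So each $a_r$ lowers the filtration by one, while contraction preserves it. The resulting class comes from $F_{\le-k}T_V\mathrm{Eis}_P\sigma$, which is zero for large $k$. ∎

### 6.2. The very general fibre

Put $A_0=Z(\widehat M)^\circ$, and let $\phi=\phi_M\chi$ with $\chi$ very general. Some power of Frobenius then generates a dense subgroup of $A_0$. So the centralizer $S$ of $\phi$ lies in $\widehat M$ and has identity component $A_0$. Moreover $R\Gamma(W,\widehat{\mathfrak g}/\widehat{\mathfrak m})=0$. Thus $\mathcal C_M\to\mathcal C$ is étale and stabilizer-preserving at $\phi$. By Luna's lemma, $\mathcal C$ is a gerbe over a smooth base near $\phi$.

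Let $\mathcal W'_M$ be the sum of those summands of $\mathcal W_M$ over $\mathcal C_M$ whose blocks induce to blocks of $\mathcal W'$. Put $\mathcal A_M=\mathcal H(\mathcal W'_M,\mathcal W'_M)$. A subscript $\phi$ denotes the derived fibre.

**Proposition 6.2.** *Both $\mathcal A_\phi$ and $\mathcal A_{M,\phi}$ are finite-dimensional representations of $S/A_0$ in degree zero. One has dimension one if and only if the other does.*

*Proof.* The relevant Bernstein varieties are étale over $\phi$, and the induced representations above $\phi$ are irreducible. By (Q4),
$$X_M:=\mathcal W'_M\otimes\Lambda(\phi)=\bigoplus\sigma,\qquad X:=\mathcal W'\otimes_R\Lambda(\phi)=i_PX_M.$$
Here $\sigma$ runs through the irreducible quotients of $\mathcal W'_M$ with parameter $\phi$, and $P$ is any parabolic with Levi $M$.

For $V\in\operatorname{Rep}\widehat G$, distinct $A_0$-weight spaces $V(\nu)$ have disjoint Frobenius eigenvalues. Decomposing Lemma 3.1 by these eigenvalues gives
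$$(V(\nu)\otimes\mathcal A_\phi)^S\simeq\operatorname{RHom}\big(\mathcal W',\mathrm{Eis}_P(T_{V(\nu)}X_M)\big).$$

By (3.1), this vanishes if $\nu$ has positive degree. Using the opposite parabolic, it also vanishes if $\nu$ has negative degree. In degree zero, (3.1) and (Q4) identify it with $\operatorname{RHom}(\mathcal W'_M,T_{V(\nu)}X_M)$. That vanishes for $\nu\ne0$, since the two objects then lie on different components of $\mathrm{Bun}_M$.

Every irreducible representation of $S$ occurs in some $V$. So $A_0$ acts trivially on both fibres, and
$$(V\otimes\mathcal A_\phi)^S\simeq(V\otimes\mathcal A_{M,\phi})^S\quad\text{for all }V.\tag{6.2}$$
Both fibres are finite-dimensional by (Q4), because $S/A_0$ is finite.

They lie in nonnegative degrees by Corollary 3.6. Suppose $\mathcal A_{M,\phi}$ has cohomology in a positive degree. Taking a top cohomology group, we get a nonzero map $j^*T_V\sigma\to\sigma'[-i]$ on $M$, with $i>0$ and $\sigma'$ generic supercuspidal. By Proposition 5.1 and (Q5), $j_!\sigma'=j_*\sigma'$. Adjunction gives a nonzero map $\sigma\to j^*T_{V^*}\sigma'[-i]$, contradicting Corollary 3.6. By (6.2), both fibres lie in degree zero.

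Finally, both fibres are unital algebras, so each is one-dimensional exactly when it is the trivial representation of $S$. If one is trivial, then (6.2) shows that the unit of the other accounts for all its multiplicities. ∎

### 6.3. Endgame

*Proof of Theorem 1.1(1).* The isotypic components of the sheaves $H^i(\mathcal A)$ form a countable family of finitely generated $R$-modules. They are all free at a very general point. By Proposition 6.2, $\mathcal A$ is a vector bundle in degree zero over the generic point of $\operatorname{Spec}R$. Let $r$ be its rank.

Now take any closed orbit $O$, with stabilizer $S$, and use the notation of §6.1. For $\rho\in\operatorname{Irr}S$, choose $V\in\operatorname{Rep}\widehat G$ containing $\rho$. The finite $\widehat R$-algebra $\operatorname{End}(V\otimes\mathcal O\otimes_R\widehat R)$ surjects onto $\operatorname{End}_S(V)$. Lifting an idempotent gives a vector bundle $\mathcal V_\rho$ over $\mathcal C\times_R\widehat R$ with fibre $\rho$. It is complete by Proposition 6.1.

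Since $Z$ is Gorenstein, the objects $\Gamma_O\mathcal V_\rho$ are, up to a common shift, all the indecomposable injective equivariant sheaves supported on $O$. Proposition 4.6 therefore gives
$$\Gamma_O\mathcal A\simeq\bigoplus_a\Gamma_O\mathcal V_{\rho_a}[n_a].$$

By Proposition 6.1, each finite sum of the $\mathcal V_{\rho_a}[n_a]$ is a direct summand of $\mathcal A\otimes_R\widehat R$. Comparing over the generic point gives $n_a=0$ and $\sum\dim\rho_a\le r$. The sum is thus finite. By completeness again, $\mathcal A\otimes_R\widehat R$ is a vector bundle, necessarily of rank $r$.

It remains to see that $\mathcal A$ is finitely generated. The torus $A_0$ is a maximal torus of the stabilizer of every $\phi_M\chi$. It acts trivially on the fibre of $\mathcal A$ there, by specialization from very general $\chi$. So all stabilizers of closed orbits act through their component groups.

There are finitely many such stabilizers up to conjugacy, by Luna's slice theorem. Hence a single $V\in\operatorname{Rep}\widehat G$ contains every irreducible constituent of these fibres. By Nakayama's lemma over each $\widehat R$, the finitely generated $R$-module $\operatorname{Hom}(V\otimes\mathcal O,\mathcal A)$ generates $\mathcal A$. So $\mathcal A$ is coherent, and hence a vector bundle. ∎

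*Proof of Theorem 1.1(2).* We claim that $a_\psi$ is fully faithful over $\mathcal C$ exactly when there is one generic block over $\mathcal C$ and its algebra $\mathcal A$ has rank one.

If $a_\psi$ is fully faithful, then the part of $\mathcal W$ over $\mathcal C$ has endomorphism ring $R$. This is a domain, so there is one block, and $\mathcal A=\mathcal O$. Conversely, the unit of an algebra which is a line bundle is an isomorphism. Then $a_\psi$ is fully faithful on perfect complexes. It takes them to compact objects, so it is fully faithful on $\mathrm{QCoh}(\mathcal C)$.

The same criterion holds for $\mathcal C_M$. By Theorem 5.2, induction is a finite-to-one surjection from the generic blocks over $\mathcal C_M$ to those over $\mathcal C$. So if either functor is fully faithful, both sets of blocks are finite, and we may take $\mathcal W'$ to include all of them.

By Proposition 6.2 and part (1), both $\mathcal A$ and $\mathcal A_M$ then have rank one. Each block contributes a nonzero summand, so there is exactly one block on each side. ∎

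*Proof of Corollary 1.2.* For a general linear group, the functor is fully faithful over components of irreducible parameters [AL; Han]. For $\mathrm{GL}_1$ this is local class field theory [FS, IX.6]. The spectral action is compatible with products, so Theorem 1.1(2) applies. Finally, the proper Levi subgroups of $G_2$ are a split torus and copies of $\mathrm{GL}_2$. ∎
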